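\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\gammahat}{\widehat{\gamma}}
\newcommand{\vL}{\varLambda}
\newcommand{\vO}{\varOmega}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\prt}{\mathsf{par}}
\newcommand{\mrk}{\mathsf{mark}}
\newcommand{\flg}{\mathsf{flag}}
\newcommand{\bit}{\mathsf{bit}}
\newcommand{\sw}{\mathsf{sw}}
\newcommand{\jmp}{\mathsf{jump}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\ptr}{\mathsf{ptr}}
\newcommand{\aux}{\mathsf{aux}}
\newcommand{\dig}{\mathsf{dig}}
\newcommand{\car}{\mathsf{car}}
\newcommand{\lft}{^{\leftarrow}}
\newcommand{\dwn}{^{\downarrow}}

\begin{document}

\title[Perfect local rules without long range order]
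{Perfect local rules without long range order and the Bombieri/Taylor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite set of Wang tiles whose tilings form a minimal and uniquely ergodic system which is mixing of all orders and has countable Lebesgue spectrum. The same is done for subshifts of finite type over $\ZZ^d$ and for Delone sets with local rules in $\RR^d$, for every $d\geq 2$. Thus, the unique ground state of a nearest neighbour interaction need not show long range order in any correlation function. This settles a question going back to Radin and Berend/Radin.

A variant of the construction gives a uniquely ergodic Delone system with perfect local rules and pure point diffraction, one of whose elements has vanishing Bombieri/Taylor amplitude at every non-zero frequency.
\end{abstract}

\maketitle

\section{Introduction}

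Local rules are the usual explanation for the existence of quasicrystals, and Bragg peaks are the way quasicrystals are recognized. We take up two questions on the link between them. The first is whether local rules which single out one structure must give it some kind of long range order. The second is whether the Bragg peaks of such a structure, if there are any, can be found by the formula of Bombieri/Taylor. Both answers are negative, and both come from the same set of tiles. This section gives the background and an informal account of the results.

\smallskip

Let $\vL\subset\RR^d$ be a Delone set with diffraction measure $\gammahat$ in the sense of Hof \cite{Hof}. The atoms of $\gammahat$ are the Bragg peaks. Bombieri/Taylor \cite{BT} asked which distributions of matter have such peaks. Their way of finding them led to the formula
$$(*)\qquad \gammahat(\{\xi\})=\lim_{R\to\infty}\Big|\frac{1}{(2R)^d}\sum_{p\in\vL\cap[-R,R]^d}\exp(-2\pi i\,\xi\cdot p)\Big|^2,$$
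known as the Bombieri/Taylor conjecture. Our starting point is the work of Lenz \cite{Len}. It identifies the intensity of a Bragg peak with the squared norm of an eigenfunction of the associated dynamical system. It proves $(*)$ for almost every element of an ergodic system, and for every element of a system which is linearly repetitive or is uniquely ergodic with continuous eigenfunctions. General uniquely ergodic systems are left open there (see \cite[Remark 10]{BL2} as well). The inequality $\geq$ in $(*)$, with an upper limit, always holds \cite{LS}.

In this way both the existence and the calculation of Bragg peaks become spectral questions on uniquely ergodic systems. From the point of view of physics the relevant systems are those of \emph{finite type}. They are defined by finitely many local rules and so are ground states of interactions of finite range. If such a system is minimal, the rules are called \emph{perfect}. The Penrose tilings are the basic example.

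\smallskip

The question of how much order a uniquely ergodic system of finite type must have was put forward by Radin \cite{Rad1,Rad2} and Berend/Radin \cite{BR}, who asked whether there are chaotic tilings. It is what remains of the crystal problem once periodicity has been given up. Such a system has zero entropy \cite{Rad2}. By the theorem of Mozes \cite{Moz} on local rules for substitutions it can be weakly mixing \cite{Rad1,BR}. However, substitution systems are not mixing \cite{DK,Sol}. They retain long range order, in that some correlations do not decay. Complete absence of such order means that
$$(**)\qquad \int\prod_{j=0}^s F_j(\vL-t_j)\,dm(\vL)\longrightarrow\prod_{j=0}^s\int F_j\,dm\qquad\text{as }\min_{i\neq j}|t_i-t_j|\to\infty$$
for all $s$ and all bounded observables $F_j$, where $m$ is the invariant measure.

Mixing examples are known once one of the requirements is dropped. The systems of finite type of Ledrappier \cite{Led} and Mozes \cite{Moz2} are not uniquely ergodic. Interactions of infinite range allow mixing unique ground states \cite{Rad2}. The pinwheel tiling \cite{Rad3} owes its decay of correlations to tiles in infinitely many orientations and does not give a lattice model. To our knowledge, no uniquely ergodic subshift of finite type other than a point was known to satisfy $(**)$, even for $s=1$.

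Our main result, Theorem \ref{main} in Section \ref{Disorder}, gives uniquely ergodic systems with perfect local rules over $\ZZ^d$ and $\RR^d$, $d\geq2$, which satisfy $(**)$ for all $s$ and have countable Lebesgue spectrum. Spectrally they cannot be distinguished from a Bernoulli or Poisson process. Apart from the trivial peak at the origin, the diffraction of every local decoration is absolutely continuous.

\smallskip

Theorem \ref{BTfail} in Section \ref{Conjecture} deals with the second question. It gives a uniquely ergodic system with perfect local rules and pure point diffraction, and an element of it for which the right hand side of $(*)$ is zero at every $\xi\neq0$. So local rules do not rescue the conjecture, not even as a statement on the positions of the peaks.

\smallskip

The construction is explicit and uses no simulation theorem. In Section \ref{Counters} we define a limit periodic sequence from a hierarchy of binary counters. On every interval, many of its bits are almost exactly independent. In Section \ref{Rules} we force this sequence along each axis by local rules. We then let the bits displace whole lattice hyperplanes against each other. The result is a deterministic version of the ideal paracrystal of Hosemann \cite{HB}. The displacements wash out all correlations, including those of the hierarchy which produces them.

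Several ingredients have a history. The dyadic hierarchy is a variant of that of R.~M.~Robinson \cite{RMR} (see also \cite{DLS}). Counters with coprime periods inside such a hierarchy were used by Gangloff/Sablik \cite{GS} to obtain minimality. Changing the shapes of tiles in order to change the spectrum appears in \cite{BR,CS}, and mixing time changes of rotations were constructed by Fayad \cite{Fay}.

\section{Dynamical systems and local rules}\label{Generalities}

This section fixes notation and describes the deformation procedure. Throughout, $d\geq2$ and $G$ is $\ZZ^d$ or $\RR^d$, with Haar measure $dt$ and dual group $\Ghat=\RR^d/\ZZ^d$ or $\RR^d$. We write $|\cdot|$ for the maximum norm, $e_1,\dots,e_d$ for the unit vectors, and $e(s):=\exp(2\pi is)$.

A \emph{coloured set} is a uniformly discrete subset of $G$ whose points carry colours from a fixed finite set. Taking distinct positive numbers as colours, we may regard it as a translation bounded measure and use the vague topology, as in \cite{BL,Len}. A \emph{system} is a compact translation invariant set $\vO$ of non-empty coloured sets. It is \emph{strictly ergodic} if it is minimal and uniquely ergodic. The \emph{$R$-patches} of $\vL$ are the coloured sets $(\vL-t)\cap[-R,R]^d$, $t\in G$.

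\begin{definition}
A system $\vO$ is of finite type if for each $R$ its elements have only finitely many $R$-patches up to translation, and if for some $R$ it contains every coloured set all of whose $R$-patches occur in $\vO$.
\end{definition}

For $G=\ZZ^d$, with an extra symbol for empty sites, this is a subshift of finite type. By the usual recoding its rules can be taken between nearest neighbours, so for $d=2$ it is given by Wang tiles. For $G=\RR^d$ the colours can be removed by replacing each point $p$ of colour $j$ by the pair $p$, $p+\varepsilon_je_1$ with small distinct $\varepsilon_j>0$.

An invariant probability measure $m$ gives the unitary representation $T_tF(\vL):=F(\vL-t)$ on $L^2(\vO,m)$, whose inner product is taken linear in the second argument. The system has \emph{countable Lebesgue spectrum} if on the orthogonal complement of the constants $T$ is equivalent to countably infinitely many copies of the regular representation of $G$. It is \emph{mixing of all orders} if $(**)$ holds for all $s$. The \emph{Palm measure} $\nu$ of $m$ is the measure on $\vO_0:=\{\vL\in\vO:0\in\vL\}$ with
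\begin{equation}\label{campbell}
\int_\vO\sum_{p\in\vL}\Phi(p,\vL-p)\,dm(\vL)=\int_G\int_{\vO_0}\Phi(t,\vL)\,d\nu(\vL)\,dt
\end{equation}
for all measurable $\Phi\geq0$. It determines $m$.

For $f\in C(\vO_0)$ consider the weighted combs $\sum_{p\in\vL}f(\vL-p)\delta_p$. If $\vO$ is uniquely ergodic, they all have the same diffraction measure $\gammahat_f$. Moreover, for $\varphi\in C_c(G)$ and $\check\varphi(\xi):=\int\varphi(t)e(\xi\cdot t)\,dt$,
\begin{equation}\label{dworkin}
|\check\varphi|^2\,\gammahat_f\ \text{ is the spectral measure of }\ \vL\mapsto\sum_{p\in\vL}\varphi(p)f(\vL-p),
\end{equation}
see \cite{BL} and \cite[Section 5]{Len}.

Now let $X$ be a subshift over $\ZZ^d$ with shift $S^n\omega=\omega(\cdot+n)$. A \emph{deformation} is a map $c:\ZZ^d\times X\to G$ with $c(n+n',\omega)=c(n,\omega)+c(n',S^n\omega)$, such that each $c(e_r,\omega)$ depends only on $\omega(0)$ and, for some integer $M>0$,
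\begin{equation}\label{close}
|c(n,\omega)-Mn|\leq M|n|/2\quad\text{for all $n$ and $\omega$.}
\end{equation}
Let $\vL(\omega)$ have a point of colour $\omega(n)$ at $c(n,\omega)$ for each $n\in\ZZ^d$, and put
$$\vO_c:=\{t+\vL(\omega):t\in G,\ \omega\in X\}.$$

\begin{prop}\label{deform}
Let $X$ be a strictly ergodic subshift of finite type with invariant measure $\mu$, and let $c$ be a deformation. Then $\vO_c$ is a strictly ergodic system of finite type consisting of Delone sets. The map $\omega\mapsto\vL(\omega)$ is a homeomorphism onto $(\vO_c)_0$, and it identifies the Palm measure with $\rho\mu$ for some $\rho>0$.
\end{prop}

\begin{proof}
We have $\vL(S^n\omega)=\vL(\omega)-c(n,\omega)$, so by \eqref{close} different $n$ give points at distance at least $M/2$. Given $t$ and $n$, choose $n'$ with $|t-c(n,\omega)-Mn'|\leq M/2$. Then \eqref{close} gives
$$|t-c(n+n',\omega)|\leq\tfrac12|t-c(n,\omega)|+\tfrac34M.$$
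Hence every $t$ is within $2M$ of $\vL(\omega)$. Compactness, minimality and finiteness of the number of patches follow.

The colour of a point determines the vector $c(e_r,\cdot)$ leading to its \emph{successor} in direction $r$. The $d$ successor maps are commuting bijections of each element of $\vO_c$. Reading the colours along them from the origin recovers $\omega$ from $\vL(\omega)$, which gives the homeomorphism. A bijection moving points by bounded distances changes the number of points of a given kind in a large cube only by a boundary term. So, by \eqref{campbell}, the Palm measure of any invariant probability measure is $S$-invariant, and thus a multiple of $\mu$. This gives unique ergodicity.

Finally, let all $R$-patches of $\vL$ occur in $\vO_c$, with $R$ large. Then $\vL$ is non-empty, and the successor maps are commuting bijections of $\vL$, since this is a local property. Reading colours from some $p\in\vL$ gives a configuration $\omega$ which obeys the rules of $X$, and $p+\vL(\omega)\subset\vL$. Any point of $\vL$ is within $2M$ of a point of $p+\vL(\omega)$. In an element of $\vO_c$, two points this close are joined by at most $4d$ successor or predecessor steps. Hence the same is true in $\vL$, and $\vL=p+\vL(\omega)$.
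\end{proof}

\section{A hierarchy of counters}\label{Counters}

Here we define the sequence which will drive the deformations and show that it looks random on intervals. Put $q:=d+1$ and
$$w_0:=3,\qquad w_{k+1}:=2^{w_k}-1.$$
All $w_k$ are odd, so $3$ divides none of $w_1,w_2,\dots$. By $\gcd(2^a-1,2^b-1)=2^{\gcd(a,b)}-1$ and induction, the $w_k$ are pairwise coprime. Hence $\ZZ$ is dense in the compact ring
$$K:=\ZZ_2\times\prod_{k\geq0}\ZZ/w_k\ZZ,$$
where $\ZZ_2$ denotes the $2$-adic integers. We give $K$ its Haar probability measure.

The \emph{level} $\ell(x)\in\{0,1,\dots,\infty\}$ of $x\in K$ is the valuation of its $2$-adic component. The set $x+\ZZ$ has at most one point of infinite level. We call $x$ \emph{generic} if it has none, which is the case almost surely. If $\ell(x)=k<\infty$, then $x=2^k(2i+1)$ for a unique $i\in K$, the \emph{index} of $x$. The points of level $k$ in $x+\ZZ$ form a progression of step $2^{k+1}$, along which the index increases by one. If $x$ has level $k+1$ and index $i$, then $x-2^k$ has level $k$ and index $2i$.

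Let $x$ have level $k<\infty$ and index $i$, and put $x^-:=x-2^{k+1}$. Let $\val(x)\in\{1,\dots,2^{w_k}-1\}$ be the representative of $i$ modulo $w_{k+1}$. We number its binary digits $0,\dots,w_k-1$, starting from the least significant one. The \emph{label} of $x$ consists of $x\bmod6$, of $k\bmod q$, and of the following entries, the first five of which lie in $\{0,1\}$:
\begin{itemize}
\item $\prt(x):=i\bmod2$.
\item $\mrk(x)=1$ if and only if $i\equiv0\bmod w_k$. Then $x$ is \emph{marked}.
\item $\flg(x)=1$ if and only if $i\equiv0\bmod w_{k+1}$, that is, all digits of $\val(x)$ are $1$. Then $x$ is \emph{flagged}.
\item $\bit(x)$ is the digit number $(i\bmod w_k)$ of $\val(x)$.
\item $\sw(x):=\max\{\flg(x),\,\sw(x^-)(1-\mrk(x))\}$. This is a switch which is turned on by a flag and off by the next mark.
\item $\jmp(x):=\sw(x)\prt(x)-\sw(x^-)\prt(x^-)$.
\end{itemize}
There are finitely many labels. The last two entries are needed only for Section \ref{Conjecture}. Consecutive levels are linked by
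\begin{equation}\label{link}
\mrk(x)=\flg(x-2^k)\quad\text{if }\ell(x)=k+1.
\end{equation}

Let $\cF_k$ be the $\sigma$-algebra on $K$ generated by the $2$-adic component and the components modulo $w_0,\dots,w_k$. It determines the levels of all points of $x+\ZZ$ and the labels of those of level less than $k$. For $N\geq1$ let $k(N)$ be the least $k$ with $w_k\geq N$. Since $w_k\geq4^k$, we have
\begin{equation}\label{slow}
2^{k(N)}\leq2\sqrt N.
\end{equation}

\begin{lemma}\label{random}
Let $I$ be an interval of $N$ integers and $k=k(N)$. Conditionally on $\cF_k$, the joint law of the variables $\bit(x+n)$ with $n\in I$ and $\ell(x+n)\geq k$ is within total variation distance $2N2^{-N}$ of the law of independent fair bits.
\end{lemma}

\begin{proof}
Fix $l\geq k$, put $w:=w_l$, and condition on $\cF_l$. The points of level $l$ in $x+I$ have indices $i,\dots,i+h-1$ with $h\leq w$. So the residues $r_s:=(i+s)\bmod w$, $0\leq s<h$, are known and distinct. The value $V$ of $\val$ at the first of these points is uniform on $\{1,\dots,2^w-1\}$. If $V\leq2^w-h$, the bit of the point with index $i+s$ is the digit number $r_s$ of $V+s$.

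Let $V'$ be uniform on $\{0,\dots,2^w-1\}$, coupled so that $V=V'$ if $V'\neq0$. Modulo $2$, the digit number $r_s$ of $V'+s$ is the same digit of $V'$ plus a function of the lower digits of $V'$. Ordering the $r_s$ increasingly, we see that these $h$ digits are independent and fair. They agree with our bits outside an event of probability $h2^{-w}\leq w2^{-w}$.

The bits of level $l$ are determined by $\cF_{l+1}$. Exposing the levels one after the other, we obtain a total error of at most $\sum_{l\geq k}w_l2^{-w_l}\leq2w_k2^{-w_k}\leq2N2^{-N}$.
\end{proof}

\section{Local rules for the counters}\label{Rules}

The aim of this section is the following theorem. We call $z\in K^d$ generic if all its coordinates are.

\begin{theorem}\label{sft}
There exist a strictly ergodic subshift of finite type $X$ over $\ZZ^d$ and a continuous map $\pi:X\to K^d$ with $\pi(S^n\omega)=\pi(\omega)+n$ such that:
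\begin{itemize}
\item[(a)] Every generic $z$ has exactly one preimage $\omega_z$.
\item[(b)] Each symbol $\omega(n)$ contains $d$ labels. For fixed $\omega\in X$ the $r$-th of them depends only on $n_r$. For $\omega=\omega_z$ it is the label of $z_r+n_r$.
\end{itemize}
\end{theorem}

\textbf{Remark.} General simulation theorems such as \cite{DR} realize computable sequences by local rules, even by minimal ones. What matters here is (a). It says that the auxiliary layers add nothing to the measurable dynamics. Otherwise they might retain long range order after the deformation.

\medskip

We first describe a set of square tiles in the plane. A tile carries a \emph{column label}, a \emph{row label}, a number $D\in\{-2,\dots,2\}$ and six bits $\ptr,\aux,\dig,\car,\dig^*,\car^*$. It is a \emph{junction} if $D=0$, and the six bits vanish otherwise. The two labels and the six bits form its \emph{content}. Each of its four edges carries a \emph{message}, which consists of $s\in\ZZ/4\ZZ$, of $s'\in\{0,1\}$ and of a content. Messages are thought of as travelling to the right and upwards. Rows and columns are called \emph{lines}. A line is \emph{odd} or \emph{even} according to the residue modulo $6$ in its label.

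Each rule below, except (R7), is imposed together with its mirror image. This is obtained by interchanging rows and columns, replacing $D$ by $-D$, and replacing $\dig,\car$ by $\dig^*,\car^*$. Label entries refer to the column label unless the row is mentioned.

\begin{itemize}
\item[(R1)] Adjacent tiles have the same message on their common edge. The column label is constant along each column. Its residue modulo $6$ increases by one from each column to the next.
\item[(R2)] In an odd row, $D=0$ on odd columns and $D>0$ on even columns. An odd column has level entry $0\bmod q$, and it is marked if and only if its residue is $1\bmod6$.
\item[(R3)] Along a row, a tile with $D<0$ leaves $s$ unchanged. A tile with $D\geq0$ increases $s$ by one. The new value is $1$ if $D=0$ and $\prt=0$, it is $2$ if $D=1$, it is $3$ if $D=0$ and $\prt=1$, and it is $0$ if $D=2$.
\item[(R4)] Along an odd row $s'=0$. Along an even row, a tile with $D=-2$ leaves $s'$ unchanged, one with $D=-1$ takes it from $0$ to $1$, and one with $D\geq0$ takes it from $1$ to $0$.
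\item[(R5)] Along a row, a junction replaces the content of the message by its own content. Other tiles pass it on.
\end{itemize}
Thus a tile receives the contents of the nearest junctions to its left and below it. We denote their entries by the superscripts $\leftarrow$ and $\downarrow$.
\begin{itemize}
\item[(R6)] If $D=1$, then $\mrk=\flg\lft$, and the level entry exceeds that of the junction to the left by $1\bmod q$.
\item[(R7)] At a junction, $\aux=\ptr\lft$ and $\ptr=\aux\dwn$. If the row is marked, then $\ptr=\mrk$.
\item[(R8)] At a junction in an unmarked row, $\car=\car\dwn\dig\dwn$ and $\dig\equiv\dig\lft+\car\lft\bmod2$. At a junction in a marked row, $\car=1$, $\flg=\car\dwn\dig\dwn$ and $\dig\equiv\dig\lft+\car\lft+\flg\lft\bmod2$.
\item[(R9)] At a junction, $\sw=\max\{\flg,\sw\lft(1-\mrk)\}$ and $\jmp=\sw\,\prt-\sw\lft\prt\lft$. If $\ptr=1$, then $\bit=\dig$.
\end{itemize}

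The \emph{standard data} of $(x,y)\in K^2$ are the following. Column $n$ has the level, index and label of $x+n$, and row $n$ has those of $y+n$. The number $D$ is the level of the column minus the level of the row, truncated to $[-2,2]$. Consider a junction of level $k$ with column index $i$ and row index $j$, and let $r:=j\bmod w_k$. There $\ptr=1$ if and only if $i\equiv j\bmod w_k$, and $\aux=1$ if and only if $i-1\equiv j\bmod w_k$. Further, $\dig$ is the digit number $r$ of the number $\val$ of the column, and $\car$ is the product of its digits $0,\dots,r-1$. The starred bits are defined symmetrically. The messages along lines of finite level are then uniquely determined by (R3)--(R5).

For generic $x,y$ these data form a tiling obeying all rules. Indeed, (R2)--(R4) describe the order in which the levels occur, (R6) is \eqref{link}, (R7) says that $\ptr$ is constant on the diagonals of the grid of junctions of one level, (R8) is binary addition of one with $2^{w_k}-1$ followed by $1$, and (R9) repeats the definition of the labels.

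\begin{lemma}\label{forced}
For every tiling obeying the rules there is a unique $(x,y)\in K^2$ such that each line of finite level has the standard label, the standard messages along it, and the standard values of $D$ and of the six bits on its tiles. The point $x$ depends only on the column labels.
\end{lemma}

\begin{proof}
\emph{Step 1: The levels.} Put $P_0=Q_0=\ZZ$. We construct cosets $C_k\subset P_k$ and $R_k\subset Q_k$ of $2^{k+1}\ZZ$ such that, with $P_{k+1}:=P_k\setminus C_k$ and $Q_{k+1}:=Q_k\setminus R_k$,
\begin{equation}\label{signs}
D=0\text{ on }C_k\times R_k,\qquad D>0\text{ on }P_{k+1}\times R_k,\qquad D<0\text{ on }C_k\times Q_{k+1}.
\end{equation}
For $k=0$ take the odd lines and use (R2). Suppose \eqref{signs} holds up to $k$. In a row of $R_k$, the tiles with $D\geq0$ are those in the columns of $P_k$. By (R3), $\prt$ alternates along $C_k$. So
$$C_{k+1}:=\{n+2^k:n\in C_k\text{ and column $n$ has }\prt=0\}$$
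is a coset of $2^{k+2}\ZZ$. Again by (R3), $D=1$ on $C_{k+1}\times R_k$ and $D=2$ on $P_{k+2}\times R_k$. Symmetrically we obtain $R_{k+1}$, with $D=-1$ on $C_k\times R_{k+1}$ and $D=-2$ on $C_k\times Q_{k+2}$.

Consider a row of $R_{k+1}$. Between two consecutive columns of $C_k$, where $D=-1$, there is one column of $P_{k+1}$. All other columns in between belong to some $C_l$ with $l<k$ and have $D=-2$. Hence (R4) forces $D\geq0$ on $P_{k+1}\times R_{k+1}$. Symmetrically, $D\leq0$ on $C_{k+1}\times Q_{k+1}$. So $D=0$ on $C_{k+1}\times R_{k+1}$. By (R3), zero and positive values alternate in the row, so $D>0$ on $P_{k+2}\times R_{k+1}$. With the mirror image, this is \eqref{signs} for $k+1$.

The nested cosets $P_k$ and $Q_k$ determine unique $2$-adic components of $x$ and $y$ for which $C_k$ and $R_k$ are the lines of level $k$. We have shown that $D$ and $\prt$ are standard on these lines. So are the level entries, by (R2) and (R6).

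\emph{Step 2: The counters.} The residues modulo $6$ fix the components of $x,y$ modulo $w_0$, and by (R2) the marks of level $0$ are standard. Suppose the components up to $w_k$ have been chosen so that the marks of level $k$ are standard. Consider the grid of junctions of level $k$. Each of its diagonals meets a marked row, so $\ptr$ and $\aux$ are standard by (R7).

The marked rows cut the grid into bands of $w_k$ rows, each beginning with a marked row. In one band, the bits $\dig$ of a column are the digits of a number $V\in\{0,\dots,2^{w_k}-1\}$. By (R8), the column is flagged if and only if $V=2^{w_k}-1$. In this case the next column holds the number $1$, and otherwise it holds $V+1$. Since every column has a predecessor, $V=0$ does not occur. Thus $V$ runs through a single cycle of length $w_{k+1}$. There is a unique component of $x$ modulo $w_{k+1}$ which makes the flags of level $k$ standard. Flags are column labels, so $V=\val$ in every band. The same applies to rows. Now (R9) shows that the remaining entries of level $k$ are standard, and (R6) and \eqref{link} show that the marks of level $k+1$ are standard.

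The messages are then standard by (R3)--(R5). Finally, $x$ was read off from the column labels alone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sft}]
Let $X'$ consist of the tuples $(\omega^2,\dots,\omega^d)$ of planar tilings which obey the rules and have the same column labels. Regard such a tuple as the configuration $n\mapsto(\omega^r(n_1,n_r))_{r=2}^d$ on $\ZZ^d$. Then $X'$ is a subshift of finite type. Lemma \ref{forced} gives an equivariant map $\pi:X'\to K^d$ satisfying (a) and (b). The standard data of a line of finite level are locally constant in $(x,y)$. So $\pi$ has closed graph and is continuous. Every invariant probability measure on $X'$ projects to Haar measure, so $X'$ is uniquely ergodic by (a). It remains to achieve minimality by finitely many further rules.

Let $\emptyset\neq E\subset\{1,\dots,d\}$. The \emph{$E$-state} of $\omega\in X'$ lists the following parts of the tiles $\omega^r(0,0)$: the whole tile if $1,r\in E$; the column label and the upper message if $1\in E$, $r\notin E$; the row label and the right message if $1\notin E$, $r\in E$. Along a line of infinite level, messages do not change when they cross lines of finite level. Hence, if $z=\pi(\omega)$ satisfies
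\begin{equation}\label{except}
\ell(z_r)=\infty\text{ for }r\in E,\qquad z_r\text{ generic for }r\notin E,
\end{equation}
then $\omega$ is determined by $z$ and its $E$-state.

Let $z'$ be generic with $\ell(z'_r)\geq k\geq1$ for $r\in E$. The label and messages of a line of level $l$ depend only on the $2$-adic components and the components modulo $w_0,w_l,w_{l+1}$. The messages change only at lines of level at least $l-1$. So the $E$-state of $\omega_{z'}$ is unaffected by
\begin{itemize}
\item changing the components modulo $w_1,\dots,w_{k-1}$ of $z'_r$ for $r\in E$,
\item moving $z'_r$ within a suitable set of $2^{k-1}$ consecutive points of $z'_r+\ZZ$ for $r\notin E$.
\end{itemize}

Call an $E$-state \emph{recurrent} if it is the $E$-state of $\omega_{z'}$ for generic $z'$ with $\min_{r\in E}\ell(z'_r)$ arbitrarily large. As there are finitely many states, there is a $J$ such that the $E$-state of $\omega_{z'}$ is recurrent whenever this minimum is at least $J$. Let $X$ be the set of $\omega\in X'$ such that, for all $n$ and $E$, the $E$-state of $S^n\omega$ is recurrent whenever all coordinates of $\pi(S^n\omega)$ in $E$ have level at least $J$. By continuity of $\pi$ this is a local rule. So $X$ is of finite type, and it contains all $\omega_z$.

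Let $\omega\in X$ lie over a non-generic point $z$. After a shift, \eqref{except} holds for some $E$, and the $E$-state of $\omega$ is recurrent. Choose generic points $z^{(h)}$ realizing this state, whose levels in $E$ tend to infinity. Their coordinates in $E$ agree with those of $z$ modulo $w_0$, as these residues are part of the state. Since $\ZZ$ is dense in $K$, the two operations above let us arrange $z^{(h)}\to z$. Any limit point of $(\omega_{z^{(h)}})$ lies over $z$ and has the $E$-state of $\omega$, so it equals $\omega$. Thus the configurations over generic points are dense in $X$. Every orbit closure projects onto $K^d$ and therefore contains all of them. Hence $X$ is minimal.
\end{proof}

We can now specify the deformations. Fix $u_0,\dots,u_d\in G$ generating a dense subgroup of $G$, and put $u_l:=u_{l\bmod q}$. Let $v$ be one of the two functions of the label given by
\begin{equation}\label{steps}
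v(x):=\bit(x)\,u_{\ell(x)}\qquad\text{or}\qquad v(x):=\jmp(x)\,u_{\ell(x)}.
\end{equation}
Fix an integer $M\geq2d\max_l|u_l|$. Let $c(e_r,\omega)$ be $Me_r$ plus the value of $v$ on the $r$-th label of $\omega(0)$. By Theorem \ref{sft}(b) this extends to a deformation. For generic $z$ we write $\vL_z:=\vL(\omega_z)$ and have
\begin{equation}\label{cocycle}
c(n,z):=c(n,\omega_z)=Mn+\sum_{r=1}^dA(n_r,z_r),
\end{equation}
where $A(0,x)=0$ and $A(n+1,x)-A(n,x)=v(x+n)$ for $n\in\ZZ$. By Proposition \ref{deform}, $\vO_c$ is strictly ergodic and of finite type, and its Palm measure is the image of $\rho\,dz$ under $z\mapsto\vL_z$.

\section{Absence of long range order}\label{Disorder}

We come to the main result.

\begin{theorem}\label{main}
Let $d\geq2$ and $G=\ZZ^d$ or $G=\RR^d$. There exists a strictly ergodic system of finite type over $G$ which has countable Lebesgue spectrum and is mixing of all orders.
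\end{theorem}

\textbf{Remark.} (a) The dimension is optimal, as a minimal system of finite type on the line is a periodic orbit. Mixing cannot be strengthened to the Kolmogorov property, as the entropy must vanish \cite{Rad2}.

(b) By minimality the invariant measure has full support. So the system is also topologically mixing.

\medskip

The theorem has the following two consequences.

\begin{coro}
For this system and every $f\in C(\vO_0)$, the diffraction measure $\gammahat_f$ is absolutely continuous on $\Ghat\setminus\{0\}$.
\end{coro}

This is immediate from \eqref{dworkin}.

\begin{coro}
For $d\geq2$ there is a translation invariant nearest neighbour interaction on $\ZZ^d$ with finitely many states per site which has a unique translation invariant ground state measure, and this measure is mixing of all orders with countable Lebesgue spectrum.
\end{coro}

Indeed, recode to nearest neighbour rules, and give energy $1$ to each forbidden pair and energy $0$ to all others. The invariant measures of minimal energy density are those carried by the subshift.

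\medskip

For the proof of the theorem we take $\vO=\vO_c$ with the first choice in \eqref{steps}. Its invariant measure is called $m$. The function
$$\kappa(\xi):=\prod_{l=0}^d\Big|\frac{1+e(\xi\cdot u_l)}2\Big|$$
is continuous on $\Ghat$, and $\kappa(\xi)<1$ for $\xi\neq0$ by the choice of the $u_l$.

\begin{lemma}\label{decay}
Let $n\in\ZZ^d$ with $N:=|n|\geq1$. Let $f$ be an $\cF_{k(N)}^{\otimes d}$-measurable function on $K^d$ with $|f|\leq1$. Then
$$\Big|\int f(z)\,e(-\xi\cdot c(n,z))\,dz\Big|\leq\kappa(\xi)^{\lfloor2^{-q-1}\sqrt N\rfloor}+4N2^{-N}.$$
\end{lemma}

\begin{proof}
Put $k=k(N)$ and choose $r$ with $|n_r|=N$. Then $A(n_r,z_r)=\pm\sum_{j\in I}v(z_r+j)$ for an interval $I$ of $N$ integers. Condition on the other coordinates and on $\cF_k$ in the coordinate $r$. By Lemma \ref{random} we may replace the bits of level at least $k$ by independent fair bits, at the cost of the second term. A bit of level $l$ then contributes a factor of modulus $|1+e(\xi\cdot u_l)|/2$. Each of the levels $k,\dots,k+q-1$ occurs at least $\lfloor N2^{-k-q}\rfloor$ times in $z_r+I$. Now use \eqref{slow}.
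\end{proof}

For $\varphi\in C_c(G)$ and a character $\chi$ of $K^d$, define a continuous function on $\vO$ by
$$F_{\varphi,\chi}(\vL):=\sum_{p\in\vL}\varphi(p)\,\chi(\pi(\vL-p)),$$
where $\vO_0$ is identified with $X$. By \eqref{campbell}, every $H\in L^2(\vO,m)$ satisfies
\begin{equation}\label{unfold}
\int F_{\varphi,\chi}\,H\,dm=\rho\iint\varphi(t)\chi(z)H(t+\vL_z)\,dz\,dt.
\end{equation}
If this vanishes for all $\varphi$ and $\chi$, then $H=0$. So the $F_{\varphi,\chi}$ span a dense subspace. For characters $\chi',\chi$ and $\xi\neq0$ put
\begin{equation}\label{density}
W_{\chi',\chi}(\xi):=\sum_{n\in\ZZ^d}\chi(n)\int\overline{\chi'(z)}\chi(z)\,e(-\xi\cdot c(n,z))\,dz.
\end{equation}
A character depends on finitely many components. Hence Lemma \ref{decay} applies to all but finitely many terms, and the series converges absolutely and locally uniformly on $\Ghat\setminus\{0\}$. In particular, $W_{\chi',\chi}$ is continuous there.

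\begin{lemma}\label{spectral}
Let $\sigma$ be the measure with $\langle F_{\varphi,\chi'},T_tF_{\varphi,\chi}\rangle=\int e(\xi\cdot t)\,d\sigma(\xi)$. On $\Ghat\setminus\{0\}$ it has the density $\rho|\check\varphi|^2W_{\chi',\chi}$.
\end{lemma}

\begin{proof}
Put $\psi(u):=\int\varphi(s+u)\overline{\varphi(s)}\,ds=\int|\check\varphi(\xi)|^2e(-\xi\cdot u)\,d\xi$. By \eqref{unfold},
$$\langle F_{\varphi,\chi'},T_tF_{\varphi,\chi}\rangle=\rho\sum_n\int\overline{\chi'(z)}\chi(z+n)\,\psi(c(n,z)-t)\,dz.$$
Integrate against a function $g(t)$ for which $\check g$ is smooth with compact support in $\Ghat\setminus\{0\}$. As $g$ is integrable and $\sum_n|\psi(c(n,z)-t)|$ is bounded, we may do so term by term. This gives
$$\int\check g\,d\sigma=\rho\sum_n\int\check g(\xi)|\check\varphi(\xi)|^2\Big(\int\overline{\chi'(z)}\chi(z+n)\,e(-\xi\cdot c(n,z))\,dz\Big)d\xi.$$
The claim follows, as \eqref{density} converges uniformly on the support of $\check g$.
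\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Strict ergodicity and finite type were established at the end of Section \ref{Rules}.

\smallskip

\emph{Step 1: Absolute continuity.} By ergodicity, the spectral projection of $\{0\}$ is the projection onto the constants. By Lemma \ref{spectral} and density, the spectrum on their orthogonal complement is absolutely continuous. The Riemann/Lebesgue lemma gives $(**)$ for $s=1$.

\smallskip

\emph{Step 2: Multiplicity.} Fix $\xi\neq0$ and consider only characters $\chi$ of the factor $\ZZ_2^d$. They satisfy $\chi(n)=e(\eta\cdot n)$, where $\eta$ runs through the dyadic rational points of $\RR^d/\ZZ^d$. Lemma \ref{decay} gives one summable bound for the terms of \eqref{density}, valid for all these characters. Now $W_{\chi,\chi}(\xi)$ is the value at $\eta$ of the continuous function
$$\eta\mapsto\sum_ne(\eta\cdot n)\int e(-\xi\cdot c(n,z))\,dz,$$
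which is real and has mean $1$. So $W_{\chi,\chi}(\xi)>1/2$ for infinitely many $\chi$. For fixed $\chi'$, each integral in \eqref{density} is a Fourier coefficient of a fixed bounded function. By dominated convergence, $W_{\chi',\chi}(\xi)\to0$ as $\chi$ leaves every finite set. Hence, for each $h$, we can choose $\chi_1,\dots,\chi_h$ successively so that the Hermitian matrix $(W_{\chi_i,\chi_j}(\xi))$ is invertible.

It remains invertible on a neighbourhood of $\xi$, on which we may assume $\check\varphi\neq0$. By Lemma \ref{spectral}, the matrix $\rho|\check\varphi|^2(W_{\chi_i,\chi_j})$ is almost everywhere a Gram matrix of $h$ vectors in the fibre of the spectral decomposition. So the multiplicity is at least $h$ at Lebesgue almost every point of this neighbourhood. As $\xi\neq0$ and $h$ were arbitrary, the spectrum is countable Lebesgue.

\smallskip

\emph{Step 3: Splitting into two clusters.} We prove $(**)$ by induction on $s$. Approximating one function at a time, we may assume $F_j=F_{\varphi_j,\chi_j}$. Consider a sequence of tuples $(t_0,\dots,t_s)$ with $t_0=0$ and $\min_{i\neq j}|t_i-t_j|\to\infty$. We are free to pass to subsequences.

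The function $v$ is bounded and locally constant outside a closed null subset of $K$. By uniform distribution, $A(n,x)/n\to\int v$ uniformly in generic $x$ as $|n|\to\infty$. Thus
\begin{equation}\label{lln}
c(n,z)=Ln+o(|n|)\quad\text{uniformly in }z,
\end{equation}
where the linear map $L$ is invertible by \eqref{close}. Put $\tau_j:=L^{-1}t_j$ and $N:=\lceil\max_j|\tau_j|\rceil$. For some $r$, the $r$-th coordinates of $\tau_0,\dots,\tau_s$ have a gap of length at least $(N-1)/s$. It splits $\{0,\dots,s\}$ into non-empty sets $J_0\ni0$ and $J_1$. We may assume that $r$, $J_0$ and $J_1$ are constant along the sequence. Let $I$ be the set of integers in the middle third of the gap, and put $H_a:=\prod_{j\in J_a}T_{t_j}F_j$ for $a=0,1$. We claim that
\begin{equation}\label{slide}
\int H_0\,(T_uH_1-H_1)\,dm\longrightarrow0
\end{equation}
for every fixed $u$ in the group $\varGamma$ generated by $u_0,\dots,u_d$.

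By \eqref{unfold}, applied to the factor $F_0$,
$$\int H_0\,T_uH_1\,dm=\rho\iint\varphi_0(t)\chi_0(z)\prod_{j=1}^s\Big(\sum_n\varphi_j\big(t+c(n,z)-t_j-1_{J_1}(j)u\big)\chi_j(z+n)\Big)dz\,dt.$$
By \eqref{lln}, for large $N$ we may restrict the $j$-th sum to $|n-\tau_j|\leq N/(4s)$. Put $k:=k(4N+1)$, and condition on the coordinates other than $z_r$ and on $\cF_k$ in the coordinate $r$. For large $N$ this fixes the values of all characters involved. The integrand is then a function of the bits of level at least $k$ in $z_r+\{-2N,\dots,2N\}$. It is bounded uniformly in $N$ for all values of these bits, because \eqref{close} and the separation of the points hold for any bits. By Lemma \ref{random} we may take the bits to be independent and fair, with an error $o(1)$.

For $n$ in the $j$-th sum, the interval between $0$ and $n_r$ misses $I$ if $j\in J_0$ and contains $I$ if $j\in J_1$. So by \eqref{cocycle} the bits in $z_r+I$ enter only through $\Sigma:=\sum_{i\in I}v(z_r+i)$. More precisely, $\Sigma$ and $u$ enter only through $\pm\Sigma-u$, with one fixed sign. Up to a constant, $\Sigma=\sum_{l=0}^dB_lu_l$, where the $B_l$ are symmetric binomial variables, independent of each other and of the remaining bits. Each has at least $\lfloor2^{-k-q}\,\#I\rfloor$ trials, and this number tends to infinity by \eqref{slow}. Shifting such a variable by a fixed integer changes its law by $o(1)$ in total variation. This proves \eqref{slide}.

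\smallskip

\emph{Step 4: Conclusion.} Put $\beta:=\prod_{j\in J_1}\int F_j\,dm$. Let $U\subset\varGamma$ be finite and $\overline H_1:=\frac1{\#U}\sum_{u\in U}T_uH_1$. By the induction hypothesis,
$$\|\overline H_1-\beta\|_2^2\longrightarrow\frac1{(\#U)^2}\sum_{u,u'\in U}\prod_{j\in J_1}\langle T_uF_j,T_{u'}F_j\rangle-|\beta|^2.$$
By Step 1, the right hand side is as small as we wish if $U$ consists of many points far apart from each other. By \eqref{slide}, $\int H_0H_1\,dm=\int H_0\overline H_1\,dm+o(1)$. As $H_0$ is uniformly bounded, we obtain $\int H_0H_1\,dm-\beta\int H_0\,dm\to0$. The induction hypothesis for $H_0$ finishes the proof.
\end{proof}

\section{The Bombieri/Taylor conjecture for systems with local rules}\label{Conjecture}

In this section $G=\RR^d$, and $\vO=\vO_c$ is defined by the second choice in \eqref{steps}. The displacements now cancel at typical places, but not at all places.

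\begin{theorem}\label{BTfail}
The system $\vO$ is strictly ergodic, of finite type, and has pure point spectrum. Each of its underlying point sets is pure point diffractive with infinitely many Bragg peaks. Nevertheless, there is a $\vL\in\vO$ such that
$$\lim_{R\to\infty}\frac1{(2R)^d}\sum_{p\in\vL\cap[-R,R]^d}f(\vL-p)\,e(-\xi\cdot p)=0$$
for all $\xi\neq0$ and all $f\in C(\vO_0)$. In particular, $(*)$ fails for $\vL$ at every non-zero Bragg peak.
\end{theorem}

\textbf{Remark.} (a) Taking for $f$ the restriction of an eigenfunction, we see that no non-constant eigenfunction is continuous. This is consistent with \cite[Theorem 5]{Len}, which also shows that $(*)$ holds, for each $\xi$, at almost every element of $\vO$.

(b) Without local rules, related phenomena are known. E.~A.~Robinson \cite{Rob} found a uniquely ergodic system with divergent Wiener/Wintner averages. The scrambled Fibonacci tiling of Frank/Sadun \cite{FS} has pure point spectrum and no non-constant continuous eigenfunction.

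\medskip

For $x\in K$ let $\sigma_l(x)$ and $g_l(x)$ be the values of $\sw$ and of $\sw\cdot\prt$ at the last point of level $l$ strictly before $x$. Then $g_l(x+1)-g_l(x)$ equals $\jmp(x)$ if $\ell(x)=l$ and vanishes otherwise. So
\begin{equation}\label{cobound}
A(n,x)=\sum_{l\geq0}\big(g_l(x+n)-g_l(x)\big)u_l.
\end{equation}
Only the levels occurring between $x$ and $x+n$ contribute. Hence $A(n,x)=O(\log|n|)$.

\begin{lemma}\label{bad}
There is a generic $x\in K$ such that, for every $\xi\neq0$ and $\theta\in\RR$,
$$\frac1N\sum_{|n|\leq N}e\big(\theta n-\xi\cdot A(n,x)\big)\longrightarrow0,\quad N\to\infty.$$
\end{lemma}

\begin{proof}
\emph{Step 1: Choice of $x$.} Take any $2$-adic component outside $\ZZ$ and any component modulo $w_0$. We identify $x+n$ with the position $n$. Once the components up to $w_k$ are chosen, the marks of level $k$ cut $\ZZ$ into intervals of length $2^{k+1}w_k$, each beginning with a mark. In the interval containing $0$, let $n_k$ be the first point of level $k$ with odd index. Choose the component modulo $w_{k+1}$ so that $n_k$ is flagged. Then the switch of level $k$ is on from $n_k$ to the end of this interval.

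The neighbouring flags $n_k\pm2^{k+1}w_{k+1}$ have even index. By \eqref{link}, the points $n_k+2^k\pm2^{k+1}w_{k+1}$ are consecutive marks of level $k+1$. Since $|n_k|\leq2^{k+1}w_k$, the origin lies near the middle between them. So the choice of $n_{k+1}$ gives $\sigma_{k+1}(x+n)=1$ for $|n|\leq2^{k+1}(w_{k+1}-w_k-4)$. In particular,
\begin{equation}\label{on}
\sigma_l(x+n)=1\quad\text{for }l\geq2\text{ and }|n|\leq w_l.
\end{equation}

Let $a_0,a_1,\dots$ be the $2$-adic digits of $x+n-1$. The last point of level $l$ before $x+n$ has odd index if and only if $a_l=a_{l+1}$. Thus
\begin{equation}\label{gray}
g_l(x+n)=\sigma_l(x+n)\,1_{\{a_l=a_{l+1}\}}.
\end{equation}

\emph{Step 2: The estimate.} Let $w_k\leq N<w_{k+1}$ with $k$ large, and put $J:=\lfloor w_{k-2}/2\rfloor$. Cut $\ZZ$ into the intervals of length $2^J$ on which $a_J,a_{J+1},\dots$ are constant. Call such an interval good if it lies in $[-N,N]$ and $\sigma_{k-2},\sigma_{k-1},\sigma_k$ are constant on it. A switch changes at most twice per flag, so these three functions change $O(N/w_{k-1})$ times in $[-N,N]$. As $2^J=O(\sqrt{w_{k-1}})$, the good intervals cover all but $o(N)$ points.

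On a good interval, the functions $g_l$ with $l\leq k$ have the period $P:=2^{k+2}w_0\cdots w_{k-2}$. So their contribution to $e(-\xi\cdot A(n,x))$ in \eqref{cobound} is a sum of $P$ exponentials in $n$ with coefficients of modulus at most $1$. For $l>k$ we use \eqref{on} and \eqref{gray}. Any exponential in $n$ is a product of unimodular functions of the single digits $a_0,\dots,a_{J-1}$. Therefore each of the $P$ resulting sums over these digits is a matrix product, taken between two vectors of Euclidean length $\sqrt2$. Its factors are unitary diagonal matrices and the matrices
$$Z_l=\begin{pmatrix}\zeta_l&1\\1&\zeta_l\end{pmatrix},\quad0\leq l\leq J-2,$$
where $\zeta_l=1$ for $l\leq k$ and $\zeta_l=e(-\xi\cdot u_l)$ for $l>k$. We have $\|Z_l\|=\max|\zeta_l\pm1|\leq2$, with equality only if $\zeta_l=\pm1$. As $2\xi\neq0$, there is a residue $l\bmod q$ with $2\xi\cdot u_l\notin\ZZ$. So, for some $\lambda=\lambda(\xi)<1$, the sum over a good interval has modulus at most
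$$P\,2^J\lambda^{\lfloor(J-k-2)/q\rfloor}.$$
This is $o(2^J)$, because $k+\log P=O((\log w_{k-2})^2)=o(J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BTfail}]
The set where $g_l\neq0$ has measure at most $w_l/w_{l+1}$. So $g:=\sum_lg_lu_l$ is almost everywhere a finite sum. For $t\in\RR^d$ and almost every $z$, consider the coloured set with a point of colour $\omega_z(n)$ at
$$t+Mn+\sum_{r=1}^dg(z_r+n_r),\quad n\in\ZZ^d.$$
By \eqref{cocycle} and \eqref{cobound} it is a translate of $\vL_z$. It depends only on the class of $(t,z)$ in the compact group $(\RR^d\times K^d)/\{(Mn,n):n\in\ZZ^d\}$. We obtain a measurable equivariant map from this group to $\vO$, which sends Haar measure to the unique invariant measure. Thus $\vO$ is a measurable factor of a group rotation and has pure point spectrum. By \eqref{dworkin} the diffraction is pure point. The autocorrelation of a Delone set has an atom at the origin, so the diffraction measure has infinite mass. Hence there are infinitely many Bragg peaks.

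Take $x$ from Lemma \ref{bad}, and put $z:=(x,\dots,x)$ and $\vL:=\vL_z$. Since $c(n,z)=Mn+O(\log|n|)$, it suffices to show
$$N^{-d}\sum_{|n|\leq N}f(S^n\omega_z)\,e(-\xi\cdot c(n,z))\longrightarrow0$$
for $f\in C(X)$ and $\xi\neq0$. If $f=\chi\circ\pi$ for a character $\chi$, the sum is by \eqref{cocycle} a constant times a product of $d$ sums as in Lemma \ref{bad}, and the claim follows. These continuous functions span a dense subspace of $L^1(X,\mu)$ by Theorem \ref{sft}(a). By unique ergodicity, replacing $f$ by $f'\in C(X)$ changes the upper limit of the modulus by at most $2^d\|f-f'\|_1$. This gives the claim for all $f$.
\end{proof}

\end{document}
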